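\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\def\e{\varepsilon}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\M{\mathbb R^{m\times d}}
\def\CC{\mathcal C}
\def\GG{\mathcal G}
\def\TT{\mathcal T}
\def\Id{{\rm Id}}
\def\dx{\,dx}
\def\dxy{\,dx\,dy}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title[Quasiconvex integrals as limits of one pair potential]{Exact representation of quasiconvex integrals\\ as limits of a single pair potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

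\begin{abstract}
We show that every quasiconvex integrand with standard growth is exactly the density of the $\Gamma$-limit of the double integrals obtained by rescaling one continuous, translation-invariant pair potential of finite range. The potential is given by a universal formula. If the integrand has the corresponding symmetries, the potential depends only on the distances in the reference and deformed configurations. We also determine all densities produced by the interaction with a given quasiconvex local term. The construction applies to Bravais lattices and to homogeneous isotropic bond-based peridynamics.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the behaviour as $\e\to0$ of the double integrals
\begin{equation}\label{intro-F}
F_\e(u):=\frac1{\e^d}\int_{\Omega\times\Omega}f\Bigl(\frac{y-x}\e,\frac{u(y)-u(x)}\e\Bigr)\dxy,
\end{equation}
where $\Omega\subset\R^d$ and $u\in L^p(\Omega;\R^m)$. The pair potential $f(h,\zeta)$ is independent of $\e$, vanishes for large $|h|$, and has growth $p$ in $\zeta$. These energies concentrate on the diagonal, and their $\Gamma$-limit is a local functional
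\begin{equation}\label{intro-Phi}
\Phi(u):=\int_\Omega W(\nabla u(x))\dx .
\end{equation}
Lower semicontinuity forces $W$ to be quasiconvex. We prove that there is no other restriction: every quasiconvex $W$ with growth $p$ is obtained from a continuous potential (Theorem \ref{main}). One may take
\begin{equation}\label{intro-f}
f(h,\zeta)=\rho(|h|)\bigl(W(\gamma(|\zeta|))+\Lambda P(h,\zeta)\bigr),
\end{equation}
where $\Lambda$ is the growth constant of $W$. The kernel $\rho$, the penalty $P$ and the continuous curve $\gamma\colon[0,+\infty)\to\M$ do not depend on $W$. The result also holds with symmetries. In particular, the limits of the potentials $f=w(|h|,|\zeta|)$ are precisely the quasiconvex densities invariant under $O(m)$ and $O(d)$ (Corollary \ref{range}).

Our starting point is the compactness theorem of Braides and Dal Maso \cite{BDM} for sums of a double integral and a local integral. They show, for scalar $u$, that the concentrating part of the double integral contributes to the local density of the limit, which in general is not known explicitly. Related representation theorems are proved in \cite{AABPT} for vector-valued energies of convolution type, modelled on those of \cite{BBM}, and in \cite{AC} for lattice energies. These results leave open the inverse problem of determining which densities occur.

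The known evidence suggested a small class. If $f$ is convex in $\zeta$, or more generally if affine maps are optimal, then $W(A)=\int f(h,Ah)\,dh$. This formula is the origin of the Cauchy relations, and of the value $1/4$ of the Poisson ratio in bond-based peridynamics \cite{S}. In the nonlinear setting, Bellido, Cueto and Mora-Corral \cite{BCM} proved that very few hyperelastic densities are recovered from isotropic frame-indifferent potentials by the limit procedure of \cite{BMP}. That procedure passes through a homogeneous blow-up of the potential and through the energy of affine maps. Our potentials are not homogeneous functions and our recovery sequences oscillate at the scale $\e$, so the two results do not conflict.

Larger classes of limits have been sought by changing the model, for instance through many-body or simplicial interactions \cite{BK,EP}. In linear elasticity they have also been obtained from composites with a designed geometry and unbounded contrast \cite{CS}. In \eqref{intro-F} there is no geometry to design, since all points of the body obey the same law. Moreover this law is fixed and has standard growth, and $W$ is attained rather than approximated.

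Formula \eqref{intro-f} expresses a function of $md$ variables through functions of fewer variables, in analogy with Kolmogorov's superposition theorem \cite{Ko}. As in that theorem, the functions involved oscillate strongly, and they cannot in general be smooth (Remark \ref{smooth}). The result is thus a statement on the scope of pair interactions and not a proposal of realistic potentials.

The proof uses maps with values in a set of Cantor type, chosen so that the single number $|u(y)-u(x)|$ records a position, a value and a gradient at both $x$ and $y$. The main difficulty is the lower bound, since a competitor might show different data to different neighbours. Euclidean geometry prevents this (Section \ref{rigidity}). Here we adapt an argument from the reconstruction of generic point sets from unlabelled distances \cite{BoK,GGTZ}. In Section \ref{construction} this rigidity is turned into an inequality, without error terms, on a finite set of points. In Section \ref{representation} the inequality is averaged over lattices, a device that goes back to Gobbino \cite{G}.

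In Section \ref{local} we return to the functionals of \cite{BDM}, with a quasiconvex local term $\int_\Omega g_0(\nabla u)\dx$. A separate argument shows that its interaction with Borel potentials produces exactly the quasiconvex densities $W\ge g_0$.

Section \ref{examples} contains two applications. The first is the analogue of the main theorem on a Bravais lattice. The second concerns elastic solids. Finite potentials depending only on distances give limits that do not resist compression, as shown for a class of peridynamic models by Mengesha and Scott \cite{MS}. We prove that, if some bond lengths are forbidden, one potential yields any prescribed isotropic frame-indifferent quasiconvex energy with growth $p$, up to a global reflection.

\section{Setting of the problem}

\subsection{Notation}
We fix $d\ge2$, $m\ge1$, $1<p<+\infty$, and a bounded connected open set $\Omega\subset\R^d$ with Lipschitz boundary. Matrices carry the Euclidean norm. All $\Gamma$-limits are taken in the strong topology of $L^p(\Omega;\R^m)$. The letter $C$ denotes positive constants that may change from line to line; up to the end of Section \ref{construction} they depend only on $d$, $m$ and $p$.

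\subsection{Hypotheses}
We consider Borel functions $W\colon\Omega\times\M\to[0,+\infty)$ such that, for some $\Lambda\ge1$ and all $x$ and $A$,
\begin{equation}\label{hyp}
W(x,\cdot)\hbox{ is quasiconvex},\qquad \Lambda^{-1}|A|^p-\Lambda\le W(x,A)\le\Lambda(1+|A|^p).
\end{equation}
These conditions imply (see \cite[Proposition 2.32]{D}) that
\begin{equation}\label{lip}
|W(x,A)-W(x,B)|\le C\Lambda(1+|A|^{p-1}+|B|^{p-1})|A-B|.
\end{equation}
For an open set $\Omega'\subset\Omega$ we put $\Phi(u,\Omega'):=\int_{\Omega'}W(x,\nabla u)\dx$ if $u\in W^{1,p}(\Omega';\R^m)$, and $\Phi(u,\Omega'):=+\infty$ otherwise. We write $\Phi(u):=\Phi(u,\Omega)$.

A pair $(Q,R)\in O(d)\times O(m)$ acts by $(h,\zeta)\mapsto(Qh,R\zeta)$ on $\R^d\times\R^m$ and by $A\mapsto RAQ^T$ on $\M$. We fix one of the following groups $\GG$.

\smallskip\noindent
(a) {\em General interactions}: $\GG=\{(\Id,\Id),(-\Id,-\Id)\}$. Every $W$ is $\GG$-invariant.

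\noindent
(b) {\em Central forces}: $\GG=\{\pm\Id\}\times O(m)$. Invariant potentials depend only on $h$ and $|\zeta|$.

\noindent
(c) {\em Isotropic central forces}: $\GG=O(d)\times O(m)$. Invariant potentials depend only on $|h|$ and $|\zeta|$.

\subsection{A lower-semicontinuity lemma}
We shall use the following variant of a classical result.

\begin{lemma}\label{lsc}
Let $W$ and $W_j$ satisfy \eqref{hyp} on $\Omega'$, and suppose that
$$\int_{\Omega'}\sup_{|A|\le M}|W_j(x,A)-W(x,A)|\dx\to0\quad\hbox{for every }M>0.$$
If $v_j\in W^{1,p}(\Omega';\R^m)$ and $v_j\to u$ in $L^p(\Omega';\R^m)$, then $\Phi(u,\Omega')\le\liminf_j\int_{\Omega'}W_j(x,\nabla v_j)\dx$.
\end{lemma}

\begin{proof}
We may assume that the lower limit is a finite limit. Then $v_j\rightharpoonup u$ in $W^{1,p}$, and we may assume that $\nabla v_j$ generates a Young measure $(\nu_x)$. For $\psi\in C_c(\M;[0,1])$ the limit is at least
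$$\lim_j\int_{\Omega'}\psi(\nabla v_j)W(x,\nabla v_j)\dx=\int_{\Omega'}\int\psi(A)W(x,A)\,d\nu_x(A)\dx.$$
We let $\psi$ increase to $1$ and use the inequality $\int W(x,A)\,d\nu_x(A)\ge W(x,\nabla u(x))$, which holds almost everywhere for gradient Young measures and quasiconvex integrands with growth $p$ \cite{KP}.
\end{proof}

\section{Rigidity of generic distances}\label{rigidity}
Let $\CC\subset[0,1]$ be the Cantor set, whose points we call {\em labels}. The real line contains a homeomorphic copy of $\CC$ that is algebraically independent over $\Q$ \cite{vN,My}. Splitting it into $m$ copies of $\CC$, we obtain a continuous map $\kappa\colon\CC\to\R^m$ such that
\begin{equation}\label{generic}
\hbox{the family }(\kappa_l(c))_{c\in\CC,\,1\le l\le m}\hbox{ is algebraically independent over }\Q.
\end{equation}

A {\em site} is a triple $a=(\alpha,c,\tau)$, where $\alpha$ is an integer power of $2$, $c\in\CC$ and $\tau\in\Q^m$. Its position is
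$$U(a):=\alpha\kappa(c)+\tau.$$
By \eqref{generic} the map $U$ is injective. A {\em bond} $b=[a,a']$ is an ordered pair of sites with $c\ne c'$, taken up to the addition of the same rational vector to $\tau$ and $\tau'$. Its {\em reverse} is $[a',a]$. We set $\zeta(b):=U(a')-U(a)\neq0$ and call $|\zeta(b)|$ the {\em length} of $b$.

A {\em configuration} on a finite set $I$ is a family $u=(u_i)_{i\in I}$ in $\R^m$. A {\em representation} of $u$ is a formula
\begin{equation}\label{rep}
u_i=y+RU(a_i)\qquad(i\in I),
\end{equation}
where $y\in\R^m$, $R\in O(m)$, and the sites $a_i$ have distinct labels.

\begin{lemma}\label{unique}
{\rm(i)} Two bonds with the same length are equal or reverse to each other.

{\rm(ii)} If $\#I\ge m+2$, then $R$ and the bonds $[a_i,a_j]$ in \eqref{rep} are determined by $u$.
\end{lemma}

\begin{proof}
Introduce a variable $x_c\in\R^m$ for every label $c$. The squared length of $[a,a']$ is the value at $x=\kappa$ of the rational polynomial
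\begin{equation}\label{poly}
|\alpha'x_{c'}-\alpha x_c+\tau'-\tau|^2.
\end{equation}
By \eqref{generic} this value determines the polynomial, whose coefficients determine the bond up to reversal. This proves (i).

In (ii) the label of $a_i$ is the only label common to the bonds of lengths $|u_j-u_i|$, $j\ne i$. This fixes the orientation of all the bonds. The vectors $\zeta[a_i,a_j]$ span $\R^m$ by \eqref{generic}, so that $R$ is determined as well.
\end{proof}

The next result says that bonds which fit together in $\R^m$ must agree at their common endpoints. Its first two steps follow an argument used in \cite{GGTZ} for finite generic sets.

\begin{proposition}\label{rigid}
Let $u$ be a configuration on $I$, with $\#I\ge m+4$. Suppose that for all $i\ne j$ the number $|u_j-u_i|$ is the length of a bond, and let $\ell\{i,j\}$ be the set of the two labels of that bond. If $\ell$ is injective, then $u$ has a representation.
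\end{proposition}

\begin{proof}
For a set $H$ of edges of the complete graph on $I$, we regard $\ell(H)$ as a graph whose vertices are labels.

\smallskip\noindent{\em Step 1. If every subgraph of $\ell(H)$ has a vertex of degree at most $m$, then the numbers $|u_j-u_i|^2$, $\{i,j\}\in H$, are algebraically independent over $\Q$.}

We can order the vertices of $\ell(H)$ so that each has at most $m$ earlier neighbours. Consider the Jacobian matrix at $x=\kappa$ of the polynomials \eqref{poly} associated with $H$, and group its rows according to the later endpoint of the edge. The matrix is block triangular. The diagonal block of a label $c'$ has at most $m$ rows, which are non-zero multiples of vectors $\alpha'\kappa(c')-\alpha\kappa(c)+\tau'-\tau$ with different labels $c$. These are linearly independent by \eqref{generic}. Hence the Jacobian has full row rank and the polynomials are algebraically independent. By \eqref{generic} so are their values.

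\smallskip\noindent{\em Step 2. The map $\ell$ sends triangles to triangles.}

The squared distances of $m+2$ points of $\R^m$ satisfy a non-trivial rational polynomial relation, since the Gram determinant of $m+1$ vectors vanishes. Let $H$ be the set of edges of an $(m+2)$-point subset of $I$. By Step 1, $\ell(H)$ has a subgraph with all degrees at least $m+1$. Such a graph has at least $\binom{m+2}2$ edges, with equality only if it is complete on $m+2$ vertices. Since $\#H=\binom{m+2}2$, the graph $\ell(H)$ is complete.

A three-point subset of $I$ is the intersection of the $(m+2)$-point subsets containing it. As $\ell$ is injective, the image of its three edges is an intersection of complete graphs. It is therefore a triangle.

\smallskip\noindent{\em Step 3. There are distinct labels $c_i$ such that $\ell\{i,j\}=\{c_i,c_j\}$.}

For fixed $i$ the two-point sets $\ell\{i,j\}$ are distinct, and they intersect pairwise by Step 2. There are at least four of them, so they have a common element $c_i$. If $c_i=c_j$ with $i\ne j$, the images of all three edges of a triangle containing $i$ and $j$ would contain $c_i$, against Step 2. The claim follows.

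\smallskip\noindent{\em Step 4. Conclusion.}

Fix $o\in I$. For $j\neq o$ write the bond of length $|u_j-u_o|$ as $[(\lambda_j,c_o,0),a_j]$, so that
\begin{equation}\label{spheres}
|u_o-u_j|^2=|\lambda_j\kappa(c_o)-U(a_j)|^2.
\end{equation}
Let $\mathbb F$ be the field of the real numbers that are algebraic over the field generated by the coordinates of $\kappa(c_j)$, $j\ne o$. The mutual distances of the points $u_j$, $j\ne o$, belong to $\mathbb F$. By the Gram--Schmidt process we may then assume, after an isometry, that these points lie in $\mathbb F^m$. Any $m+1$ of them are affinely independent, because the corresponding Gram determinant is non-zero by Step 1.

Subtracting one of the equations \eqref{spheres} from the others, we obtain a linear system for $u_o$. It gives $u_o=\varphi(\kappa(c_o))$ for a polynomial map $\varphi$ with coefficients in $\mathbb F$. The coordinates of $\kappa(c_o)$ are algebraically independent over $\mathbb F$, hence
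$$|\varphi(x)-u_j|^2=|\lambda_jx-U(a_j)|^2\qquad\hbox{for all }x\in\R^m\hbox{ and }j\ne o.$$
Comparing degrees we find $\varphi(x)=Lx+y$. The quadratic terms give $L^TL=\lambda_j^2\,\Id$, so that $\lambda_j=\lambda$ does not depend on $j$ and $L=\lambda R$ with $R\in O(m)$. The linear terms give $u_j=y+RU(a_j)$. Thus \eqref{rep} holds with $a_o:=(\lambda,c_o,0)$.
\end{proof}

\section{Construction of the potential}\label{construction}

\subsection{The stencil}
Let $K_0:=\{0,\dots,m+1\}^d$ and $K_1:=\{0,\dots,m+2\}^d$. We add $m+2$ points of $\Z^d$ to $K_1$, one at a time. Each is chosen so that its distances from the points already present are all different and exceed the diameter of their set; this only requires avoiding a ball and finitely many hyperplanes. Let $S$ be the set of the added points and $K:=K_1\cup S$. Then
\begin{equation}\label{sidon}
\hbox{if two different two-point subsets of $K$ have the same diameter, neither meets $S$.}
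\end{equation}
We put $r_*:=2\,{\rm diam}\,K$ and $\TT:=\{tQ:1\le t\le2,\ Q\in SO(d)\}$. Let $E$ be the set of ordered pairs of distinct points of $K$. Given $T\in\TT$, a configuration $u$ on $K$, and $e=(i,j)\in E$, we write
$$h_e:=T(j-i),\qquad\zeta_e:=u_j-u_i,\qquad s_e:=|\zeta_e|.$$
Note that $1\le|h_e|\le r_*$.

For a configuration $u$ on any finite set let $\osc u:=\max_{i,j}|u_j-u_i|$. A function of $u$, or of $(T,u)$, is called {\em dyadic} if it is continuous, is unchanged when a constant is added to $u$, and is multiplied by $2$ when $u$ is. A dyadic function defined on all configurations is bounded by a multiple of $\osc u$.

\subsection{Admissible bonds}
Every non-empty compact metric space is a continuous image of $\CC$. We may therefore fix a continuous surjection
\begin{equation}\label{surj}
(X,\theta,\widehat A)\colon\CC\to(\R^d/4r_*\Z^d)\times[0,1]^m\times\{A\in\M:\tfrac12\le|A|\le1\}.
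\end{equation}
With a site $a=(\alpha,c,\tau)$ we associate a value and a gradient,
$$V(a):=\alpha\theta(c)+\tau,\qquad A(a):=\alpha\widehat A(c).$$

\begin{definition}\rm
A bond $b=[a,a']$ is {\em admissible} if
$$\frac{\alpha'}\alpha\in\Bigl\{\frac12,1,2\Bigr\},\qquad\frac{\tau'-\tau}{\alpha\wedge\alpha'}\in\Z^m,\qquad\frac{|\tau'-\tau|}{\alpha\wedge\alpha'}\le4r_*+3\sqrt m,$$
and $X(c')-X(c)$ has a representative $h(b)\in\R^d$, necessarily unique, with $1\le|h(b)|\le r_*$. An admissible bond is {\em exact} if
$$A(a')=A(a)\quad\hbox{and}\quad V(a')-V(a)=A(a)h(b).$$
\end{definition}

Both properties are preserved by reversal, which changes the signs of $h(b)$ and $\zeta(b)$. They are also preserved when $\alpha,\alpha',\tau,\tau'$ are multiplied by the same power of $2$. We give bonds the topology of $\CC\times\CC$ in the labels and the discrete topology in $(\alpha,\alpha',\tau'-\tau)$. The admissible bonds with $\alpha\wedge\alpha'=1$ form a compact set, on which the length is continuous and positive. Hence $C^{-1}\alpha\le|\zeta(b)|\le C\alpha$ for all admissible bonds, and
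\begin{equation}\label{proper}
\hbox{the admissible bonds with length in a compact subset of $(0,+\infty)$ form a compact set.}
\end{equation}

\begin{lemma}\label{curve}
There is a continuous map $\gamma\colon[0,+\infty)\to\M$ such that $\gamma(2s)=2\gamma(s)$ for all $s$, and $\gamma(|\zeta(b)|)\in\{A(a),A(a')\}$ for every admissible bond $b=[a,a']$.
\end{lemma}

\begin{proof}
The admissible bonds with $c<c'$ form a closed set, on which the length is injective by Lemma \ref{unique}. By \eqref{proper} the length maps this set homeomorphically onto a closed subset $D=2D$ of $(0,+\infty)$. We define $\gamma(|\zeta(b)|):=A(a)$ for these bonds. Then $\gamma(s)/s$ is a continuous function on a closed subset of the circle $(0,+\infty)/2^{\Z}$. We extend it by Tietze's theorem and set $\gamma(0):=0$.
\end{proof}

Let $Z$ be the union of the $\GG$-orbits of the pairs $(h(b),\zeta(b))$ with $b$ admissible, and define $Z_0\subset Z$ in the same way with $b$ exact. By \eqref{proper} both sets are closed in $\R^d\times(\R^m\setminus\{0\})$. We give this space the Euclidean metric in the coordinates $(h,\zeta/|\zeta|,\log|\zeta|)$, and set
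$$q:=1\wedge\dist(\cdot,Z),\qquad q_0:=1\wedge\dist(\cdot,Z_0).$$
These functions are continuous, $\GG$-invariant, and unchanged when $\zeta$ is doubled. Their products with positive powers of $|\zeta|$ are understood to vanish at $\zeta=0$. Since $\gamma(|\zeta|)\ne0$ on $Z_0$, compactness and scaling give
\begin{equation}\label{coerc}
|\gamma(|\zeta|)|^p+|\zeta|^pq_0(h,\zeta)\ge C^{-1}|\zeta|^p\qquad\hbox{if }|h|\le r_*.
\end{equation}

\begin{lemma}\label{decode}
Let $T\in\TT$ and let $u$ be a non-constant configuration on $K$ such that, for every $e\in E$, either $\zeta_e=0$ or $(h_e,\zeta_e)\in Z$. Then $\zeta_e\neq0$ for all $e$. Moreover $u$ has a representation \eqref{rep} in which all bonds $[a_i,a_j]$ are admissible, and there is $Q$ such that $(Q,R)\in\GG$ and
$$h_e=Q\,h[a_i,a_j]\qquad\hbox{for all }e=(i,j)\in E.$$
If $(h_e,\zeta_e)\in Z_0$, then $[a_i,a_j]$ is exact.
\end{lemma}

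\begin{proof}
By Lemma \ref{unique}(i), on $Z$ the number $|\zeta|$ determines $|h|$. Suppose that $u_i=u_j$ with $i\ne j$. For every $l$ with $u_l\ne u_i$ we get $|l-i|=|l-j|$, so that $i,j,l\notin S$ by \eqref{sidon}. Since such an $l$ exists, we deduce both that $u$ is injective on $S$ and that $u=u_i$ on $S$. This is a contradiction, so $\zeta_e\ne0$ for all $e$.

Each $s_e$ is now the length of an admissible bond, whose two labels determine $|h_e|$. By \eqref{sidon}, Proposition \ref{rigid} applies on $S\cup\{i,j\}$ for all distinct $i,j\in K_1$. We normalize these representations by requiring $\tau=0$ at a fixed point of $S$. By Lemma \ref{unique}(ii), applied on $S$, they have the same $y$ and $R$. As $U$ is injective, they combine into a representation on $K$. Lemma \ref{unique}(i) shows that $[a_i,a_j]$ is admissible, that it is exact if $(h_e,\zeta_e)\in Z_0$, and that
\begin{equation}\label{orbit}
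(h_e,\zeta_e)\hbox{ belongs to the $\GG$-orbit of }(h[a_i,a_j],\zeta[a_i,a_j]).
\end{equation}

The sum of the vectors $h[a_i,a_j]$ around a triangle lies in $4r_*\Z^d$ and has norm at most $3r_*$, so it vanishes. Hence $h[a_i,a_j]=X_j-X_i$ for suitable $X_i\in\R^d$. Since $|X_j-X_i|=|Tj-Ti|$, there is $Q\in O(d)$ with $h_e=Qh[a_i,a_j]$ for all $e$.

It remains to check that $(Q,R)\in\GG$ in cases (a) and (b). By \eqref{orbit} we have $Q^Th_e=\sigma_eh_e$ with $\sigma_e=\pm1$. The columns of $T$ and their sum are among the vectors $h_e$. Therefore $Q=\sigma\Id$ and $\sigma_e=\sigma$ for all $e$. In case (a), \eqref{orbit} also gives $R\zeta[a_i,a_j]=\sigma\zeta[a_i,a_j]$, whence $R=\sigma\Id$.
\end{proof}

\subsection{An inequality on the stencil}
We first show that an error depending on the whole stencil can be controlled by a sum of pair terms.

\begin{lemma}\label{penal}
Let $\Theta(T,u)\ge0$ be dyadic, and suppose that $\Theta(T,u)=0$ whenever $(h_e,\zeta_e)\in Z_0$ for all $e\in E$. Then there is a continuous $\GG$-invariant function $P$ on $\R^d\times\R^m$ which vanishes on $Z_0$, satisfies $|\zeta|^pq_0(h,\zeta)\le P(h,\zeta)\le C_\Theta(1+|\zeta|^p)$, and is such that
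$$\bigl(1+(\osc u)^{p-1}\bigr)\Theta(T,u)\le\sum_{e\in E}P(h_e,\zeta_e)\qquad\hbox{for all }(T,u).$$
\end{lemma}

\begin{proof}
For non-constant $u$ let $\mu(T,u):=\max_es_eq_0(h_e,\zeta_e)/\osc u$. This function is continuous. If $\mu=0$, Lemma \ref{decode} gives $\min_es_e>0$; then all pairs $(h_e,\zeta_e)$ lie in $Z_0$, and $\Theta=0$. By translation and scaling we may restrict ourselves to the compact set where $u_0=0$ and $1\le\osc u\le2$. We find $\delta\in(0,1]$ and a continuous non-decreasing function $\omega$ on $[0,1]$, with $\omega(0)=0$ and $\omega(t)\ge t$, such that
$$\max\Bigl\{\mu,\ \frac{\min_es_e}{\osc u}\Bigr\}\ge\delta,\qquad\Theta\le\omega(\mu)\osc u .$$
Let $e$ attain the maximum in the definition of $\mu$. Then $q_0(h_e,\zeta_e)\ge\mu$ and $s_e\ge\mu\osc u$, so the first inequality gives $s_e\ge\delta\osc u$. Consequently
$$\bigl(1+(\osc u)^{p-1}\bigr)\Theta\le\delta^{-p}(s_e+s_e^p)\,\omega(q_0(h_e,\zeta_e)).$$
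Since $\Theta=0$ on constant configurations, we may take $P:=\delta^{-p}(|\zeta|+|\zeta|^p)\,\omega(q_0)$.
\end{proof}

Next we define a correction that replaces the position $U(a)$ by the value $V(a)$. Let $Y$ be the set of configurations on $K_0$ having a representation \eqref{rep} in which all bonds are admissible. By \eqref{proper} and the comparability of the numbers $\alpha_i$, the set $Y$ is closed among non-constant configurations. By the same compactness and Lemma \ref{unique}(ii), $R$ and the bonds depend continuously on $u\in Y$. Hence
\begin{equation}\label{beta}
\beta(u):=R\bigl(V(a_0)-U(a_0)\bigr)
\end{equation}
is dyadic on $Y$. Non-constant configurations, taken modulo translations and powers of $2$, form the product of a sphere and a circle. Applying Tietze's theorem to $\beta/\osc$ on this space, we extend $\beta$ to a dyadic function on all configurations on $K_0$.

Given $T\in\TT$ and a configuration $u$ on $K$, we set
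$$v_i:=u_i+\beta\bigl((u_{i+j})_{j\in K_0}\bigr)\qquad\hbox{for }i\in\{0,1\}^d.$$
For a simplex $\Sigma$ of the Kuhn triangulation of $[0,1]^d$, let $G_\Sigma(T,u)$ be the gradient of the affine map that takes the value $v_i$ at $Ti$ for every vertex $i$ of $\Sigma$. The function $G_\Sigma$ is dyadic. If $(h_e,\zeta_e)\in Z_0$ for all $e$, then in Lemma \ref{decode} all the matrices $A(a_i)$ are equal to the same $A$, and
$$v_j-v_i=R\bigl(V(a_j)-V(a_i)\bigr)=RA\,h[a_i,a_j]=RAQ^T(Tj-Ti).$$
In this case, therefore,
\begin{equation}\label{exactgrad}
G_\Sigma(T,u)=R\gamma(s_e)Q^T\qquad\hbox{for all }\Sigma\hbox{ and }e.
\end{equation}

\begin{proposition}\label{cell}
There is a continuous $\GG$-invariant function $P$, vanishing on $Z_0$ and satisfying $|\zeta|^pq_0\le P\le C(1+|\zeta|^p)$, with the following property. If $W$ satisfies \eqref{hyp} and is $\GG$-invariant, then
\begin{equation}\label{cellineq}
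W(x,G_\Sigma(T,u))\le W(x,\gamma(s_e))+\frac\Lambda{\#E}\sum_{e'\in E}P(h_{e'},\zeta_{e'})
\end{equation}
for all $x$, $T$, $u$, $\Sigma$ and $e$.
\end{proposition}

\begin{proof}
Let $\Theta(T,u)$ be the maximum, over $\Sigma$ and $e$, of the distance of $G_\Sigma(T,u)$ from the $\GG$-orbit of $\gamma(s_e)$. By \eqref{exactgrad} it satisfies the hypotheses of Lemma \ref{penal}. Since $|G_\Sigma|+|\gamma(s_e)|\le C\osc u$, the invariance of $W$ and \eqref{lip} give
$$W(x,G_\Sigma)\le W(x,\gamma(s_e))+C\Lambda\bigl(1+(\osc u)^{p-1}\bigr)\Theta .$$
A large multiple of the function given by Lemma \ref{penal} has the required properties.
\end{proof}

Finally we define the kernel. Let $T=tQ$ be a random element of $\TT$, where $t$ has a smooth density with compact support in $(1,2)$ and $Q$ is uniform in $SO(d)$. Let $e$ be uniform in $E$, all these variables being independent. The law of $h_e$ is of the form $\rho(|h|)\,dh$, with $\rho$ smooth and supported in $[1,r_*]$.

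\section{Representation of quasiconvex integrals}\label{representation}
We can now prove the main result, in which we also allow a measurable dependence on $x$. The functions $\rho$, $\gamma$ and $P$ are those of the previous section, and do not depend on $W$ or $\Omega$.

\begin{theorem}\label{main}
Let $W$ satisfy \eqref{hyp} and be $\GG$-invariant, and let
\begin{equation}\label{phi}
\phi(x,h,\zeta):=W(x,\gamma(|\zeta|))+\Lambda P(h,\zeta),\qquad f(x,h,\zeta):=\rho(|h|)\,\phi(x,h,\zeta).
\end{equation}
Then $f$ is non-negative, continuous and $\GG$-invariant in $(h,\zeta)$, and
\begin{equation}\label{growth}
\rho(|h|)\bigl((C\Lambda)^{-1}|\zeta|^p-\Lambda\bigr)\le f(x,h,\zeta)\le C\Lambda\rho(|h|)(1+|\zeta|^p),
\end{equation}
with $C=C(d,m,p)$. The functionals
$$F_\e(u):=\frac1{\e^d}\int_{\Omega\times\Omega}f\Bigl(x,\frac{y-x}\e,\frac{u(y)-u(x)}\e\Bigr)\dxy$$
$\Gamma$-converge to $\Phi$ as $\e\to0$. Moreover, if $\e_j\to0$ and $\|u_j\|_{L^p}+F_{\e_j}(u_j)$ is bounded, then $(u_j)$ is relatively compact in $L^p(\Omega;\R^m)$.
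\end{theorem}

We prove the two inequalities of $\Gamma$-convergence separately, beginning with the lower bound.

\begin{proposition}\label{liminf}
If $u_\e\to u$ in $L^p(\Omega;\R^m)$, then $\Phi(u)\le\liminf_{\e\to0}F_\e(u_\e)$.
\end{proposition}

\begin{proof}
We argue along a sequence on which the lower limit is a limit, and choose Borel representatives of $u_\e$. Let $T$ be random as above, and let $z$ be independent of $T$ and uniform in $[0,1)^d$. Consider the lattice $x_n:=\e T(n+z)$, $n\in\Z^d$. For $g\ge0$ and $i\in\Z^d$, the mean over $z$ of $\e^d\det T\sum_ng(x_{n+i})$ is $\int g\dx$. By the definition of $\rho$ we thus have $F_\e(u_\e)=\mathbb E[L_\e]$, where
\begin{equation}\label{slice}
L_\e:=\frac{\e^d\det T}{\#E}\sum_{n\in\Z^d}\ \sum_{\substack{e=(i,j)\in E\\ x_{n+i},\,x_{n+j}\in\Omega}}\phi\Bigl(x_{n+i},h_e,\frac{u_\e(x_{n+j})-u_\e(x_{n+i})}\e\Bigr).
\end{equation}

Fix an open set $\Omega'\subset\subset\Omega$. Let $n(x)$ be the index of the cell $x_n+\e T[0,1)^d$ containing $x$. For small $\e$, independently of $(T,z)$, the points $x_{n(x)+i}$ with $x\in\Omega'$ and $i\in K$ belong to $\Omega$. On $\Omega'$ let $v_\e$ be the continuous piecewise-affine interpolation, on the Kuhn triangulation of the lattice, of the values
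$$v_\e(x_n):=u_\e(x_n)+\e\beta\bigl((u_\e(x_{n+j})/\e)_{j\in K_0}\bigr).$$
For each cell meeting $\Omega'$ and each $e=(i,j)$ we apply \eqref{cellineq} at the point $x_{n+i}$ to the configuration $(u_\e(x_{n+l})/\e)_{l\in K}$. Averaging over $e$ and $\Sigma$ and summing over the cells, we obtain
\begin{equation}\label{latticebound}
L_\e\ge\int_{\Omega'}W_\e(x,\nabla v_\e)\dx,\qquad W_\e(x,A):=\frac1{\#K}\sum_{i\in K}W(x_{n(x)+i},A).
\end{equation}

Since $|\beta|\le C\osc$, we have
\begin{equation}\label{close}
|v_\e(x)-u(x)|\le C\sum_{i\in K}|u_\e(x_{n(x)+i})-u(x)|.
\end{equation}
For fixed $x$ and $T$ we can write $x_{n(x)}=x-\e T\xi$, where $\xi$ is uniform in $[0,1)^d$. Hence
$$\mathbb E\int_{\Omega'}|v_\e-u|^p\dx\le C\sum_{i\in K}\ \sup_{T,\xi}\int_{\Omega'}|u_\e(x+\e T(i-\xi))-u(x)|^p\dx\to0 .$$
In the same way, the continuity of translations for integrable functions with values in $C(\{|A|\le M\})$ gives
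$$\mathbb E\int_{\Omega'}\sup_{|A|\le M}|W_\e(x,A)-W(x,A)|\dx\to0\qquad\hbox{for all }M\in\mathbb N.$$
Along a subsequence all these integrals over $\Omega'$ tend to $0$ for almost every $(T,z)$. For such $(T,z)$, Lemma \ref{lsc} and \eqref{latticebound} yield $\liminf L_\e\ge\Phi(u,\Omega')$. We conclude by Fatou's lemma, letting $\Omega'$ increase to $\Omega$.
\end{proof}

The recovery sequences store the value and the gradient of the target function in the labels.

\begin{proposition}\label{limsup}
Let $v\in C^\infty(\R^d;\R^m)$ have bounded gradient, with $\nabla v\ne0$ almost everywhere. Then there are Borel maps $u_\e\to v$ uniformly such that $F_\e(u_\e)\to\Phi(v)$.
\end{proposition}

\begin{proof}
Where $\nabla v(x)=0$ we set $u_\e(x):=v(x)$. Elsewhere let $\alpha$ be the power of $2$ with $\alpha/2<|\nabla v(x)|\le\alpha$, and write $v(x)/\e=\alpha(n+\vartheta)$ with $n\in\Z^m$ and $\vartheta\in[0,1)^m$. Let $c$ be the smallest label that the map \eqref{surj} sends to $(x/\e,\vartheta,\nabla v(x)/\alpha)$; it is a Borel function of $x$. We define
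$$a_\e(x):=(\alpha,c,\alpha n),\qquad u_\e(x):=\e U(a_\e(x)).$$
Then $V(a_\e(x))=v(x)/\e$, $A(a_\e(x))=\nabla v(x)$, and $|u_\e-v|\le C\e|\nabla v|$. In particular the quotients $\zeta_\e(x,h):=(u_\e(x+\e h)-u_\e(x))/\e$ are uniformly bounded for $|h|\le r_*$.

Let $x$ vary in a compact subset of $\{\nabla v\ne0\}$, let $1\le|h|\le r_*$, and put $a:=a_\e(x)$ and $a':=a_\e(x+\e h)$. For small $\e$ we have $\alpha'/\alpha\in\{\frac12,1,2\}$ and $|V(a')-V(a)|\le2r_*\alpha$, so that
$$|\tau'-\tau|\le2r_*\alpha+\sqrt m(\alpha+\alpha')\le(4r_*+3\sqrt m)(\alpha\wedge\alpha').$$
Thus $b=[a,a']$ is admissible, with $h(b)=h$ and $\zeta(b)=\zeta_\e(x,h)$. These bonds stay in a compact set. The quantities $A(a')-A(a)$ and $V(a')-V(a)-A(a)h$ tend to $0$ uniformly, so every limit of these bonds as $\e\to0$ is exact. It follows that $P(h,\zeta_\e(x,h))\to0$. Lemma \ref{curve} gives $\gamma(|\zeta_\e(x,h)|)\to\nabla v(x)$. Both limits are uniform in the $x$ and $h$ considered. By dominated convergence,
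$$F_\e(u_\e)=\int_{\R^d}\rho(|h|)\int_{\Omega\cap(\Omega-\e h)}\phi(x,h,\zeta_\e(x,h))\dx\,dh\to\int_\Omega W(x,\nabla v)\dx,$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem \rm\ref{main}]
The bounds \eqref{growth} follow from \eqref{hyp}, \eqref{coerc}, the inequality $|\gamma(s)|\le Cs$, and the bounds on $P$.

The maps allowed in Proposition \ref{limsup} are dense in $W^{1,p}(\Omega;\R^m)$. Indeed, if $v\in C_c^\infty(\R^d;\R^m)$, then $v(x)+Bx$ is allowed for all but countably many matrices $B$. Since $\Phi$ is strongly continuous on $W^{1,p}$ and the upper $\Gamma$-limit is lower semicontinuous, the upper $\Gamma$-limit is at most $\Phi$. With Proposition \ref{liminf} this proves the $\Gamma$-convergence.

For the last statement we use \cite[Theorem 1.2]{P}: if $d\ge2$ and $\rho_j$ are radial probability densities concentrating at the origin, a bounded sequence in $L^p(\Omega)$ is relatively compact whenever the integrals $\int_{\Omega\times\Omega}\rho_j(y-x)|u_j(y)-u_j(x)|^p|y-x|^{-p}\dxy$ are bounded. For $\rho_j(h)=\e_j^{-d}\rho(|h|/\e_j)$ this bound follows from \eqref{growth}, since $|h|\ge\e_j$ on the support of $\rho_j$.
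\end{proof}

\begin{corollary}\label{range}
Let $W\colon\M\to[0,+\infty)$ be continuous and satisfy the growth conditions in \eqref{hyp}. The following are equivalent:

{\rm(i)} there is a continuous $\GG$-invariant potential $f(h,\zeta)$ satisfying \eqref{growth} such that, for every $\Omega$, the functionals \eqref{intro-F} $\Gamma$-converge to \eqref{intro-Phi};

{\rm(ii)} $W$ is quasiconvex and $\GG$-invariant.
\end{corollary}

\begin{proof}
Theorem \ref{main} shows that (ii) implies (i). If (i) holds, then $\Phi$ is lower semicontinuous, so $W$ is quasiconvex by Morrey's theorem (see \cite{D}). If $\Omega$ is the unit ball and $(Q,R)\in\GG$, the map $u\mapsto Ru(Q^T\cdot)$ preserves $F_\e$ and hence $\Phi$. Taking $u(x)=Ax$ we get $W(RAQ^T)=W(A)$.
\end{proof}

\begin{remark}[regularity of the potential]\label{smooth}\rm
Let $W$ be independent of $x$. If $\phi$ is replaced by a smooth $\GG$-invariant function between $\phi$ and $\phi+\eta$, the energies change by at most $\eta|\Omega|$. Smooth potentials therefore give every $W$ up to an arbitrarily small uniform error.

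For the exact statement, continuity cannot be improved to $C^1$ with the natural bounds. Suppose that $f=\rho\phi$ satisfies \eqref{growth}, with $\phi\in C^1$ and $|\nabla_\zeta\phi|\le C(1+|\zeta|^{p-1})$. Considering bounded and large $\zeta$ separately, we see that for every matrix $B$
$$\phi(h,\zeta+tBh)+\phi(h,\zeta-tBh)-2\phi(h,\zeta)\le o(t)(1+|\zeta|^p)\qquad\hbox{as }t\to0^+,$$
uniformly in $\zeta$ and in $|h|\le r_*$. Adding $\pm tBx$ to a recovery sequence for $u=0$ gives $W(tB)+W(-tB)-2W(0)\le o(t)$. This excludes the convex function $W(A)=|A|+|A|^p$.
\end{remark}

\section{Interaction with a local term}\label{local}
The maps of Proposition \ref{limsup} are not Sobolev functions, so they cannot be used when a coercive local term is present, as it is in \cite{BDM}. A different construction settles this case for Borel potentials without symmetry requirements.

\begin{theorem}\label{localthm}
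Let $g_0$ and $W$ be independent of $x$ and satisfy \eqref{hyp}. The following are equivalent:

{\rm(i)} there is a Borel potential with $0\le f(h,\zeta)\le C(1+|\zeta|^p)$, vanishing for $|h|>2$, such that the functionals
$$\Phi_\e(u):=\frac1{\e^d}\int_{\Omega\times\Omega}f\Bigl(\frac{y-x}\e,\frac{u(y)-u(x)}\e\Bigr)\dxy+\int_\Omega g_0(\nabla u)\dx,$$
extended by $+\infty$ outside $W^{1,p}(\Omega;\R^m)$, $\Gamma$-converge to $\Phi$;

{\rm(ii)} $W\ge g_0$.
\end{theorem}

\begin{proof}
Condition (ii) is necessary because $f\ge0$ and the local term is lower semicontinuous.

Assume (ii). Let $\nu$ be the normalized Lebesgue measure on the unit ball $B_1$, and let $\rho_0$ be the density of $y-x$ under $\nu^2:=\nu\otimes\nu$. The quantity $N(A):=\int\rho_0(h)(1+|Ah|^p)\,dh$ is comparable to $1+|A|^p$. If the coordinates of $h$ are linearly independent over $\Q$ and $\zeta=Ah$ with $A\in\Q^{m\times d}$, then $A$ is unique and we set
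$$\phi(h,\zeta):=\bigl(W(A)-g_0(A)\bigr)\frac{1+|\zeta|^p}{N(A)}.$$
In all other cases we set $\phi(h,\zeta):=\lambda(1+|\zeta|^p)$, with $\lambda$ to be chosen. The potential $f:=\rho_0\phi$ has the required bounds. If $u$ is piecewise affine with rational gradients, then $\Phi_\e(u)\to\Phi(u)$ by dominated convergence. Such maps are dense in $W^{1,p}$, and the upper bound follows.

Fix $\psi\in C_c^\infty(B_1)$ with $\int\psi\dx=1$. We claim that, for $\lambda$ large, every $u\in W^{1,p}(B_1;\R^m)$ satisfies
\begin{equation}\label{window}
W(M)\le\int g_0(\nabla u)\,d\nu+\int\phi(y-x,u(y)-u(x))\,d\nu^2,\qquad M:=\int\psi\nabla u\dx .
\end{equation}
Let $H_1,H_2,\dots$ be the level sets of positive measure of the maps $u(x)-Ax$, $A\in\Q^{m\times d}$. On each of them $\nabla u=A$ almost everywhere, so they are essentially disjoint. By Fubini's theorem, up to a null set, the first case in the definition of $\phi$ occurs exactly on $\bigcup_iH_i\times H_i$. Let $\mathcal E$ be the integral of $1+|u(y)-u(x)|^p$ with respect to $\nu^2$ over the complement of this union. That complement contributes $\lambda\mathcal E$ to \eqref{window}. The constants below do not depend on $\lambda$.

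Suppose first that $\nu(H_i)\le\frac12$ for all $i$. Then $\mathcal E\ge\frac12$. Averaging the triangle inequality over a third point in $B_1\setminus H_i$, we get
$$\int_{H_i\times H_i}|u(y)-u(x)|^pd\nu^2\le2^p\int_{H_i\times(B_1\setminus H_i)}|u(y)-u(x)|^pd\nu^2.$$
An integration by parts now gives $|M|^p\le C\int|u(y)-u(x)|^pd\nu^2\le C\mathcal E$. Hence $W(M)\le C\mathcal E$, and \eqref{window} holds for large $\lambda$.

Otherwise $u$ coincides with an affine map $l$, with rational gradient $A$, on a set $H=H_i$ with $\nu(H)=1-\vartheta>\frac12$. Every affine map $\tilde l$ satisfies $\sup_{B_1}|\tilde l|^p\le C\int_H|\tilde l|^pd\nu$, because $\nu(\{|\tilde l|<\delta\sup_{B_1}|\tilde l|\})\le\frac14$ for a small $\delta$ independent of $\tilde l$. Taking $\tilde l=l-u(x)$ and integrating over $x\notin H$, we obtain
$$\vartheta(1+|A|^p)+\int_{B_1\setminus H}|u-l|^pd\nu\le C\mathcal E .$$
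Since $|M-A|\le C\int_{B_1\setminus H}|u-l|\,d\nu$, it follows from \eqref{lip} and the inequalities of Young and Jensen that $W(M)\le W(A)+C\mathcal E$. On the other hand, the right-hand side of \eqref{window} is at least
$$(1-\vartheta)g_0(A)+(1-C\vartheta)\bigl(W(A)-g_0(A)\bigr)+\lambda\mathcal E\ge W(A)+(\lambda-C)\mathcal E .$$
This proves the claim.

Let $u_\e\to u$ in $L^p$ with $u_\e\in W^{1,p}$, let $\Omega'\subset\subset\Omega$, and set $v_\e(x):=\int\psi(y)u_\e(x+\e y)\,dy$. We apply \eqref{window} to $u_\e(x+\e\,\cdot)/\e$ and integrate over $x\in\Omega'$. For small $\e$ this gives $\int_{\Omega'}W(\nabla v_\e)\dx\le\Phi_\e(u_\e)$. Since $v_\e\to u$ in $L^p(\Omega';\R^m)$, the lower bound follows from Lemma \ref{lsc}.
\end{proof}

For the convex kernel of \cite[Theorem 7.1] the limit density is the sum of the densities produced by the two terms separately. Theorem \ref{localthm} shows that nothing of this structure survives for general potentials: even when $m=1$, the increment $W-g_0$ need not be convex.

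\section{Examples}\label{examples}
In this section $W$ does not depend on $x$.

\subsection{Bravais lattices}
For $h\in\Z^d$ let $\rho_h$ be the proportion of the pairs $(i,j)\in E$ with $j-i=h$. Only finitely many $\rho_h$ are non-zero. We identify a function on $\e\Z^d$ with its extension that is constant on each cube $x+[0,\e)^d$.

\begin{theorem}
Let $W$ satisfy \eqref{hyp} and be $\GG$-invariant, and let $\phi$ be given by \eqref{phi}. Then the energies
$$\sum_{h\in\Z^d}\rho_h\sum_{x,\,x+\e h\in\e\Z^d\cap\Omega}\e^d\phi\Bigl(h,\frac{u(x+\e h)-u(x)}\e\Bigr),$$
extended by $+\infty$ to the rest of $L^p(\Omega;\R^m)$, $\Gamma$-converge to $\Phi$.
\end{theorem}

\begin{proof}
The energy is the quantity \eqref{slice} with $T=\Id$ and $z=0$. Now $u_\e(x_{n(x)+i})=u_\e(x+\e i)$, so \eqref{close} gives $v_\e\to u$ in $L^p(\Omega';\R^m)$ without averaging. The lower bound follows from \eqref{latticebound} and Lemma \ref{lsc}.

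For the upper bound we restrict the maps of Proposition \ref{limsup} to $\e\Z^d$. The values of $\phi$ are bounded, and converge to $W(\nabla v(x))$ locally uniformly outside the closed null set $\{\nabla v=0\}$. Hence the sums converge to $\Phi(v)$, and we conclude by density.
\end{proof}

In particular, by case (b), every $O(m)$-invariant density satisfying \eqref{hyp} is the exact continuum limit of a monatomic crystal with finitely many types of central springs.

\subsection{Isotropic elastic solids}
An $O(m)$-invariant quasiconvex function is minimal at $A=0$, since changing the sign of a row is a rank-one modification. The densities in cases (b) and (c) therefore do not resist compression. To describe solids we must prevent folding, and we do so by forbidding some bond lengths. Let $m=d$ and $J:={\rm diag}(-1,1,\dots,1)$. No potential depending only on distances can distinguish $u$ from $Ju$, so the minimum in the next statement cannot be avoided.

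\begin{theorem}\label{solid}
Let $W$ satisfy \eqref{hyp}, and let $W(RAQ)=W(A)$ for all $R,Q\in SO(d)$. Then there is a Borel function $w\colon[0,+\infty)^2\to[0,+\infty]$, independent of $\Omega$, such that the functionals \eqref{intro-F} with $f(h,\zeta)=w(|h|,|\zeta|)$ $\Gamma$-converge to
$$\min\{\Phi(u),\Phi(Ju)\}.$$
The set $\{w<+\infty\}$ does not depend on $W$, and on it $f$ coincides with a continuous function satisfying \eqref{growth}.
\end{theorem}

\begin{proof}
We use the construction of case (c). Set $W^+(A):=W(A)$ and $W^-(A):=W(JA)$. Every matrix can be written as $R_1DR_2$ with $R_1,R_2\in SO(d)$ and $D$ diagonal, and $JDJ=D$. Hence $W(JAJ)=W(A)$, and therefore
\begin{equation}\label{sign}
W^\sigma(RAQ^T)=W(A)\qquad\hbox{if }R,Q\in O(d)\hbox{ and }\det R\det Q=\sigma.
\end{equation}

Let $\mathrm e_1,\dots,\mathrm e_d$ be the canonical basis. On the set $Y$ we define
$$\chi(u):=\alpha_0\det R\ \det\bigl(h[a_0,a_{\mathrm e_1}],\dots,h[a_0,a_{\mathrm e_d}]\bigr),$$
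and we extend $\chi$ to a dyadic function as we did for $\beta$. For a configuration $u$ on $K$ and $i\in\{0,1\}^d$ we write $\chi_i:=\chi((u_{i+j})_{j\in K_0})$. Under the hypotheses of Lemma \ref{decode} we have $\chi_i=\alpha_i\det T\det R\det Q$, so these numbers are non-zero and have the sign of $\det R\det Q$.

It follows that there is $\eta>0$ with this property: if $\zeta_e\ne0$ and $q(h_e,\zeta_e)\le\eta$ for all $e$, then for some $\sigma=\pm1$
\begin{equation}\label{lock}
\sigma\chi_i\ge\eta\osc u\qquad\hbox{for all }i\in\{0,1\}^d.
\end{equation}
Indeed, counterexamples with $\eta\to0$, normalized by $u_0=0$ and $1\le\osc u\le2$, would accumulate at a pair $(T,u)$ satisfying the hypotheses of Lemma \ref{decode}. This contradicts the continuity of $\chi$.

Let $\Theta^\sigma$ be the maximum, over $\Sigma$ and $e$, of the distance of $G_\Sigma$ from the set $\{R\gamma(s_e)Q^T:R,Q\in O(d),\ \det R\det Q=\sigma\}$. We put
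$$\Theta:=\frac{(\chi_0\vee0)\,\Theta^++((-\chi_0)\vee0)\,\Theta^-}{\osc u},$$
with $\Theta:=0$ on constant configurations. By \eqref{exactgrad} this function satisfies the hypotheses of Lemma \ref{penal}. When \eqref{lock} holds we have $\Theta^\sigma\le\Theta/\eta$. Using \eqref{sign}, the proof of Proposition \ref{cell} then gives a function $P'$, with the same continuity, invariance and bounds as $P$ and vanishing on $Z_0$, such that \eqref{lock} implies
\begin{equation}\label{cellsign}
W^\sigma(G_\Sigma)\le W(\gamma(s_e))+\frac\Lambda{\#E}\sum_{e'\in E}P'(h_{e'},\zeta_{e'}).
\end{equation}
We set $\phi:=W(\gamma(|\zeta|))+\Lambda P'$ where $\zeta\ne0$ and $q\le\eta$, and $\phi:=+\infty$ elsewhere. The potential $f:=\rho\phi$, with $0\cdot\infty=0$, depends only on $|h|$ and $|\zeta|$.

For the lower bound we follow the proof of Proposition \ref{liminf}, with $\Omega'$ connected. If $L_\e<+\infty$, then \eqref{lock} holds on every cell meeting $\Omega'$. Cells with a common vertex have the same sign $\sigma$, so by connectedness all these cells do. By \eqref{cellsign},
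$$L_\e\ge\min_{\sigma=\pm}\int_{\Omega'}W^\sigma(\nabla v_\e)\dx .$$
We apply Lemma \ref{lsc} to $W^+$ and $W^-$, and conclude as before.

For the upper bound, note that the image of the gradient of a smooth map $\R^d\to\R^d$ is a null set in $\R^{d\times d}$. After adding a small linear map, we may therefore assume that $\nabla v$ never vanishes. For small $\e$ all the bonds in the proof of Proposition \ref{limsup} with $x\in\overline\Omega$ are then admissible, so $q=0$ on them and $F_\e(u_\e)\to\Phi(v)$. By density the upper $\Gamma$-limit at $u$ is at most $\Phi(u)$. Since $F_\e(Ju)=F_\e(u)$, it is also at most $\Phi(Ju)$.
\end{proof}

As an instance take $d=3$, $p=6$, $k\ge0$, and
$$W(A)=|A|^6-54\det A+27+k(\det A-1)^2.$$
This function is polyconvex. It equals $\bigl(|A|^6-27(\det A)^2\bigr)+(27+k)(\det A-1)^2$, so it is non-negative and vanishes exactly on $SO(3)$. Its linearization at the identity has shear modulus $54$ and bulk modulus $54+2k$, hence Poisson ratio $(9+k)/(72+2k)$. By Theorem \ref{solid}, this family alone shows that homogeneous isotropic bond-based materials attain every Poisson ratio in $[\frac18,\frac12)$ in the limit of vanishing horizon.

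\end{document}
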